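\documentclass[12pt,a4paper]{amsart}
\usepackage{amssymb,amsmath}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{claim}[theorem]{Claim}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{problem}[theorem]{Problem}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\disc}{disc}
\DeclareMathOperator{\Null}{Null}
\DeclareMathOperator{\ch}{ch}

\begin{document}

\title[Maximal rank and dynamical degrees]{Compact K\"ahler spaces with the action of an abelian group whose rank is maximal for its dynamical degrees}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $G\cong\mathbb Z^r$, $r\ge2$, be a group of automorphisms of positive entropy of a compact K\"ahler space $X$. Let $k$ be the largest number of jumps in the sequence of dynamical degrees of an element of $G$. We show that $r\le k-1$. If equality holds and $X$ is not uniruled, then, whatever the dimension of $X$, a very general orbit closure is, up to a generically finite cover, the product of a $k$-dimensional torus and a factor of null entropy. If $r=\dim X-1$, then $X$ is bimeromorphic to a $Q$-complex torus, even when it is rationally connected.
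\end{abstract}

\maketitle

\section{Introduction}
All spaces are complex. Let $X$ be a normal compact K\"ahler space of dimension $n$. The \textit{$p$-th dynamical degree} $d_p(g)$ of an automorphism $g$ is the spectral radius of $g^*$ on $H^{p,p}$ of an equivariant resolution. A group acts with \textit{positive entropy} if $d_1(g)>1$ for all $g\neq1$, and with \textit{null entropy} if $d_1(g)=1$ for all $g$. By Dinh and Sibony \cite{DS04}, a free abelian group of positive entropy has rank at most $n-1$. This leads to the following problem.

\begin{problem}[{cf.~\cite[Problem 1.5]{Din12}}]\label{pro}
Describe the pairs $(X,G)$ with $n\ge3$ and $G\cong\mathbb Z^{n-1}$ of positive entropy.
\end{problem}

The model examples are the \textit{$Q$-complex tori}, i.e., the quotients of complex tori by finite groups acting freely in codimension one. Assuming that $X$ is not rationally connected, Zhang \cite{Zha16} proved that a projective $X$ is equivariantly birational to such a quotient. Zhong \cite{Zho20,Zho22} proved the same for $\mathbb Q$-factorial klt K\"ahler threefolds. For partial results on rationally connected varieties and on smaller ranks, see \cite{HTZ16} and \cite{HL19,Li26}.

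The bound $n-1$ also counts the directions in which $G$ neither expands nor contracts. To discard them, we put
$$k(G):=\max_{g\in G}\#\{1\le p\le n \mid d_p(g)\neq d_{p-1}(g)\}\le n.$$
We shall see in Lemma \ref{lem-eigen} that the rank is at most $k(G)-1$. This note treats the extremal case of the sharper bound.

\medskip\noindent
\textbf{Hypothesis:} The group $G\cong\mathbb Z^r$ acts with positive entropy on the normal compact K\"ahler space $X$, and $r=k-1\ge2$, where $k:=k(G)$.
\medskip

Problem \ref{pro} is the case $k=n$, and the main theorem of \cite{Zho22} concerns $k=n=3$. In general $n-k$ is arbitrary. For example, groups of rank two are allowed in every dimension $n\ge3$.

\begin{theorem}\label{thm-main}
Let $(X,G)$ satisfy Hypothesis, and assume one of the following.
\begin{enumerate}
\item[(a)] $X$ is not uniruled.
\item[(b)] $X$ is projective, and $K_X+D$ is pseudo-effective for some klt pair $(X,D)$, where $D$ is an effective $\mathbb Q$-divisor with $G$-periodic components.
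\item[(c)] $k=n$.
\end{enumerate}
Let $V$ be an irreducible component of the Zariski closure of a very general $G$-orbit. After passing to a subgroup of finite index in $G$, we have the following.
\begin{enumerate}
\item There is a dominant, generically finite, $G$-equivariant meromorphic map $T\times Y\dashrightarrow V$. Here $T$ is a complex torus of dimension $k$, $Y$ is a compact K\"ahler manifold, and $G$ acts diagonally, with null entropy on $Y$.
\item There is a $G$-equivariant fibration $V\dashrightarrow B$, with null entropy on $B$, whose general fibre is bimeromorphic to a $Q$-complex torus $T'/\Phi$. The torus $T'$ is isogenous to $T$, and $\Phi$ acts freely outside a finite set.
\item If $k=n$, then $V=X$, and there are $G$-equivariant holomorphic maps $X\to T'/\Phi\leftarrow T'$, the first of which is bimeromorphic. Every $G$-periodic proper subvariety of $T'/\Phi$ is a point.
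\end{enumerate}
\end{theorem}

\begin{remark}[Sharpness]
Write $T_m$ for an $m$-dimensional torus with a linear action of $\mathbb Z^{m-1}$ of positive entropy.
\begin{enumerate}
\item The theorem fails for $r=k-1=1$, because of non-Kummer K3 surfaces $S$ with an automorphism of positive entropy. It fails for $r=k-2\ge2$, because of $T_{k-2}\times S$.
\item The torus may vary with the orbit. Take a totally real field of degree $k$, and a complete curve in a Hilbert modular variety of this field with fine level structure. The units act fibrewise on the resulting non-isotrivial family of abelian varieties.
\item For $k<n$ the theorem fails for some uniruled $X$. Let $\mathcal E$ be the extension of $\mathcal O$ by $\mathcal O$ on $T_k$ given by an eigenvector in $H^1(T_k,\mathcal O)$. Then $G$ acts on $\mathbb P(\mathcal E)$, and every invariant divisor class is a multiple of the section at infinity. A general fibre of a pencil preserved by $G$ would miss this section. It would then split the extension on a finite cover, which is impossible.
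\end{enumerate}
\end{remark}

\begin{remark}[Differences with earlier work]
\ 
\begin{enumerate}
\item As in \cite{DS04,Zha16,Zho22}, we start from a sum $\xi$ of nef eigenclasses. In those papers $\xi$ is big, and the relevant Chern numbers vanish by a comparison of eigenvalues. Neither holds when $k<n$. We get the vanishing for $c_1$ by lifting sections from a hypersurface (Claim \ref{cl-c1}), and for $c_2$ by counting sections (Claim \ref{cl-c2}). The torus is then detected by a fundamental group.
\item We use several recent preprints. Their statements are collected in Theorem \ref{thm-quoted}. In particular, for $k<n$ we rely on the abundance theorem: its projective form if $V$ is projective, and also its K\"ahler form otherwise. For $k=n$, abundance is needed only in numerical dimension zero, and only for non-projective $X$.
\end{enumerate}
\end{remark}

For an arbitrary pair satisfying Hypothesis, Lemma \ref{lem-fib} gives an alternative. Either Theorem \ref{thm-main} applies to the base of the maximal rationally connected (MRC) fibration, or $G$ has null entropy on that base. We expect a $k$-dimensional torus to account for the entropy in the second case too. We prove this only under (b) or (c).

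\section{Preliminaries}
By equivariant resolution we may work on manifolds. We pass to finite-index subgroups of $G$ without comment. A \textit{fibration} is a dominant meromorphic map with irreducible general fibre, and it is \textit{equivariant} if $G$ permutes the general fibres. We then choose as its base an equivariant resolution of the closure of the family of general fibres in the cycle space. This is a compact K\"ahler manifold (cf.~\cite{BV89}) on which $G$ acts biregularly.

If a finite cover of $X$ is branched only over an invariant proper analytic subset, then a finite-index subgroup of $G$ lifts to it and commutes with the deck transformations. Indeed, a finitely generated group has finitely many subgroups of given index, and an extension of $G$ by a finite group has a centre of finite index.

Let $\Theta$ be a product of $n-2$ nef classes. By the Hodge index theorem, the form $\alpha\beta\Theta$ on $H^{1,1}(X,\mathbb R)$ has at most one positive eigenvalue. We use this in the following form.

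\begin{lemma}\label{lem-hodge}
If $\alpha^2\Theta\ge0$, $\beta^2\Theta\ge0$ and $\alpha\beta\Theta=0$, then $\alpha\Theta$ and $\beta\Theta$ are linearly dependent. If moreover $\alpha^2\Theta>0$, then $\beta\Theta=0$. For nef classes $\alpha,\beta,\gamma$ we have
$(\beta^2\Theta)(\alpha\gamma\Theta)\le2(\alpha\beta\Theta)(\beta\gamma\Theta)$.
\end{lemma}

\begin{lemma}\label{lem-eigen}
If $G\cong\mathbb Z^r$, $r\ge1$, has positive entropy, then $r\le k(G)-1$. Under Hypothesis, there are exactly $k$ non-zero homomorphisms $\lambda_i:G\to\mathbb R$ admitting a nef class $\xi_i\ne0$ with $g^*\xi_i=e^{\lambda_i(g)}\xi_i$ for all $g$. They have the following properties.
\begin{enumerate}
\item The $\lambda_i$ are the vertices of a simplex with $0$ in its interior, and $\log d_1(g)=\max_i\lambda_i(g)$.
\item $\xi_i^2=0$, $\xi_1\cdots\xi_k\neq0$, and $\xi_i$ is unique up to a scalar.
\item For each $i$ there is $g_i\in G$ with $\lambda_i(g_i)>0>\lambda_j(g_i)$ for all $j\ne i$. It satisfies $d_2(g_i)\le d_1(g_i)$.
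\end{enumerate}
\end{lemma}
\begin{proof}
Let $\lambda_1,\dots,\lambda_s$ be all such homomorphisms, and let $m_i$ be maximal with $\xi_i^{m_i}\ne0$. We recall two facts from \cite[Section 4]{DS04}. First, $\log d_1(g)=\max_i\lambda_i(g)$. Second, if $\Theta$ is a monomial in the $\xi_l$ with $\Theta\xi_i\neq0\neq\Theta\xi_j$ and $i\neq j$, then $\Theta\xi_i\xi_j\ne0$. By induction, $\prod\xi_i^{m_i}\neq0$.

Suppose that $\lambda_i(v)\le0$ for all $i$ and some $0\ne v\in G\otimes\mathbb R$. Lattice points near $\mathbb R_{>0}v$ would give integer matrices of fixed size whose spectral radii tend to $1$ from above. This is impossible. So $0$ is interior to the convex hull of the $\lambda_i$, and $s\ge r+1$.

Take $g$ with all $\lambda_i(g)\neq0$. Let $\eta$ and $a$ be the sums of the $\xi_i$ and of the $m_i$ with $\lambda_i(g)>0$. Fix a K\"ahler class $\omega$ and put $u(i,j)=\eta^i(g^{N*}\omega)^j\omega^{n-i-j}$. For $1\le p\le a$, the inequality of Lemma \ref{lem-hodge} gives
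$$\frac{u(1,p-1)}{u(0,p-1)}\ge\frac12\,\frac{u(2,p-2)}{u(1,p-2)}\ge\dots\ge2^{1-p}\frac{u(p,0)}{u(p-1,0)}>0,$$
and the last ratio is independent of $N$. Also, $g^{N*}\omega-ce^{\delta N}\eta$ is nef for some $c,\delta>0$. Hence $u(0,p)\ge c'e^{\delta N}u(0,p-1)$, and so $d_p(g)>d_{p-1}(g)$. Applying this to $g^{-1}$ and using $d_p(g^{-1})=d_{n-p}(g)$, we find $\sum m_i-a$ strictly decreasing steps as well. Thus $r+1\le s\le\sum m_i\le k(G)$.

Under Hypothesis these are all equalities. Then the sequence $d_p(g_i)$ has only one increasing step, which gives (3). If $\xi_i'$ is another choice for $\xi_i$, then $(\xi_i+\xi_i')^2=0$, so the two are proportional by Lemma \ref{lem-hodge}.
\end{proof}

\begin{notation}
Under Hypothesis we put $\xi:=\xi_1+\dots+\xi_k$. A subvariety is \textit{$\xi$-trivial} if $\xi$ is numerically trivial on it. If $X$ is projective, the construction can be made in $N^1(X)$, so $\xi_i\in N^1(X)$.
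\end{notation}

\begin{lemma}\label{lem-fib}
Assume Hypothesis, and let $X\dashrightarrow Z$ be an equivariant fibration. Then either $(Z,G)$ satisfies Hypothesis and the $\xi_i$ come from $Z$, or $G$ has null entropy on $Z$ and $\dim X-\dim Z\ge k$. Hypothesis is invariant under generically finite dominant equivariant maps.
\end{lemma}
\begin{proof}
Dynamical degrees are invariant under generically finite maps, and they satisfy the product formula \cite{DNT12}. By log-concavity, this formula says that the list of ratios $d_p/d_{p-1}$ on $X$ is the union of the list on $Z$ and the relative list. This settles the case of null entropy.

Otherwise, consider the non-zero homomorphisms attached to nef eigenclasses on $Z$. Their convex hull contains $0$, because $d_1(g)=1$ implies $d_1(g^{-1})=1$. By pull-back they are among the $\lambda_i$, so they are all the $\lambda_i$. Thus $G$ has positive entropy on $Z$, with at most $k$ jumps.
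\end{proof}

The next lemma is the main use of the maximality of the rank.

\begin{lemma}\label{lem-curves}
Let $X$ be a projective manifold satisfying Hypothesis, $H$ an ample divisor, and $C$ a curve with $\xi_i\cdot C=0$. Then $g_i^{N*}H\cdot C$ grows subexponentially in $N$, and $\xi\cdot C=0$.
\end{lemma}
\begin{proof}
Put $g=g_i$ and $d=d_1(g)$, and fix $a>1$. The class $g^{N*}H-cd^N\xi_i$ is nef for some $c>0$, and $d_2(g)\le d$. So for large $N$,
$$g^{N*}H\cdot H^{n-1}\le d^Na^{N/2},\qquad \xi_i\cdot g^{N*}H\cdot H^{n-2}\le a^{N/2}.$$
As $\xi_i^2=0$, the class $P=a^N(H+d^N\xi_i)$ satisfies $P^n>nP^{n-1}\cdot g^{N*}H$ for large $N$. Fix such an $N$ and put $h=g^N$. By Siu's inequality, $P-h^*H\equiv E$ for an effective $\mathbb R$-divisor $E$.

The multiplicities of the divisors $h^{j*}E$ at all points are bounded independently of $j$. By Demailly's regularization theorem \cite{Dem92}, there is $b$ such that $h^{j*}E+bH$ is nef for all $j$. Hence $x_j=h^{j*}H\cdot C$ satisfies $x_{j+1}\le a^Nx_j+bx_0$. Since $a$ is arbitrary, the first assertion follows.

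The $g$-orbit of $[C]$ therefore spans a rational subspace on which all eigenvalues have modulus at most $1$. Their product is $\pm1$, so they all have modulus $1$. Since $\lambda_j(g)\ne0$, each $\xi_j$ vanishes on this subspace.
\end{proof}

We next run a minimal model program that preserves $\xi$. It need not be equivariant.

\begin{lemma}\label{lem-mmp}
In the situation of Lemma \ref{lem-curves}, suppose that $X$ is not covered by $\xi$-trivial curves, and let $\varepsilon>0$. Then $K_X+\varepsilon H+t\xi_i$ is big for all $i$ and $t\gg0$. There is a $(K_X+\varepsilon H)$-MMP $X\dashrightarrow X_\varepsilon$ with $\xi$-trivial steps, such that $X_\varepsilon$ is $\mathbb Q$-factorial and terminal, and the image of $K_X+\varepsilon H+t\xi_i$ is nef for all $i$ and $t\gg0$.
\end{lemma}
\begin{proof}
If $K_X+\frac\varepsilon2H+t\xi_i$ is not pseudo-effective, then by \cite{BDPP13,MM86} $X$ is covered by curves $C$ with $(\frac\varepsilon2H+t\xi_i)\cdot C\le2n$. These have finitely many possible classes, so $\xi_i\cdot C=0$ if $t\gg0$. This contradicts Lemma \ref{lem-curves} and our assumption.

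By Diophantine approximation, write $\xi_i=\sum_l r_lA_l$ with $r_l>0$ and $A_l\equiv s_l\xi_i+w_l$ Cartier, where $s_l>0$ and $\varepsilon H+2nw_l$ is ample. Do this for every $i$. Choose general boundaries $B_0\equiv\varepsilon H$ and $B_l\equiv\varepsilon H+2nw_l$ giving terminal pairs.

Suppose that we have made some $(K+B_0)$-negative steps which are trivial on all the $A_l$. Then the $A_l$ are still Cartier, the $\xi_i$ are nef, and the pairs are klt. Let $R$ be a $(K+B_0+t\xi_i)$-negative extremal ray, and $C$ a curve of minimal degree in $R$. By the cone theorem,
$$-2n\le(K+B_0)\cdot C<0,\qquad (K+B_l)\cdot C\ge-2n.$$
Hence $w_l\cdot C>-1$, and so the integers $A_l\cdot C$ are non-negative. If $\xi_i\cdot C>0$, then $\xi_i\cdot C\ge\min r_l$, which is absurd once $t>2n/\min r_l$. So $\xi_i\cdot C=0$. Lifting $C$ to a common resolution and applying Lemma \ref{lem-curves}, we get $\xi\cdot C=0$. Thus all $A_l\cdot C$ vanish.

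Consequently, for large $t$ the $(K+B_0+t\xi_1)$-MMP with scaling is $\xi$-trivial. It terminates by \cite{BCHM10}. On its end product, a $(K+B_0+t\xi_i)$-negative extremal ray would be $\xi$-trivial, so there is none.
\end{proof}

The following count is in the spirit of Okounkov bodies.

\begin{lemma}\label{lem-count}
Let $L$ be an ample line bundle on a projective variety of dimension $n$, with Seshadri constant $e$ at a smooth point. Then $h^0(L)\le(1+n/e)^nL^n/n!$.
\end{lemma}
\begin{proof}
Order the monomials in local coordinates by degree, and then lexicographically. The dimension of a space of sections equals the number of their lowest monomials. For $p/q$ fixed and larger than $n/e$, and $q\gg0$, the bundle $pL$ separates $nq$-jets. So all exponents in $\{0,\dots,q-1\}^n$ occur for $pL$. Multiplying by $q$-th powers of sections of $L$, we get $h^0((p+q)L)\ge q^nh^0(L)$. Now let $q\to\infty$.
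\end{proof}

For a torsion-free sheaf of rank $\rho$ on a projective manifold, put $\disc=2\rho c_2-(\rho-1)c_1^2$. Let $A$ be nef and $\Theta$ a product of $n-2$ nef classes. With slopes taken against $A\Theta$, Langer's form of the Bogomolov inequality \cite[Theorem 5.1]{Lan04} reads
\begin{equation}\label{eq-langer}\tag{\dag}
(A^2\Theta)(\disc\cdot\,\Theta)+\rho^2(\mu_{\max}-\mu)(\mu-\mu_{\min})\ge0.
\end{equation}
The case of real classes follows by adding small ample classes. The next lemma is Bogomolov's restriction argument.

\begin{lemma}\label{lem-restrict}
Suppose that $A^2\Theta>0$, and let $\mathcal V$ be an $A\Theta$-semistable bundle with $\disc(\mathcal V)\cdot\Theta=0$. Then $\mathcal V|_D$ is $\Theta$-semistable for every smooth irreducible $D\in|A|$.
\end{lemma}
\begin{proof}
Let $\mathcal Q$ be a torsion-free quotient of $\mathcal V|_D$ of rank $\sigma$ and slope less than $\mu(\mathcal V)$. Put $\mathcal V'=\ker(\mathcal V\to\mathcal Q)$ and $d=A^2\Theta$. Then
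$$\disc(\mathcal V')\cdot\Theta=2\rho\sigma(\mu(\mathcal Q)-\mu(\mathcal V))-\sigma(\rho-\sigma)d<-\sigma(\rho-\sigma)d.$$
Since $\mathcal V(-D)\subset\mathcal V'\subset\mathcal V$, the sheaf $\mathcal V'$ has $\mu_{\max}-\mu\le\sigma d/\rho$ and $\mu-\mu_{\min}\le(\rho-\sigma)d/\rho$. This contradicts \eqref{eq-langer}.
\end{proof}

For a nef and big class $\xi$, let $\Null(\xi)$ be the union of the positive-dimensional subvarieties on which $\xi$ is not big. The following proposition involves no group action.

\begin{proposition}\label{prop-flat}
Let $M$ be a smooth projective threefold. Let $\xi\in N^1(M)$ be nef and big, and numerically trivial on every component of $\Null(\xi)$. Let $\mathcal V$ be a $\xi^2$-semistable bundle with $c_1(\mathcal V)\xi^2=\ch_2(\mathcal V)\xi=0$, admitting a non-zero map to $\Omega_M^1$. Then $\pi_1(M\setminus\Null(\xi))$ has a linear representation with infinite image.
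\end{proposition}
\begin{proof}
\textbf{Step 1.} Let $\mathcal W_i$ be the factors of a Jordan--H\"older filtration of $\mathcal V$. By \eqref{eq-langer} and the Hodge index theorem, $\ch_2(\mathcal W_i)\xi\le\ch_2(\mathcal W_i^{**})\xi\le0$. The left-hand terms add up to zero, so all these numbers vanish. One of the stable sheaves $\mathcal W=\mathcal W_i^{**}$ has a non-zero map $\theta$ to $\Omega^1_M$.

After a modification over finitely many points we may assume that $\mathcal W$ is locally free. This changes neither the assumptions nor the fundamental group in question. By \cite{CT15}, after a further modification over $\Null(\xi)$ we have $\xi=\omega+F$, with $\omega$ K\"ahler and $F\ge0$ a divisor with support $\Null(\xi)$. Note that $\xi F\equiv0$. Put $U=M\setminus\operatorname{Supp}F$. Since $-F$ is ample on its support, Grauert's criterion contracts this support to finitely many normal points.

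For a prime divisor $E\not\subset\operatorname{Supp}F$ we have $E\xi^2=E\xi\omega\ge E\omega^2$. So the $\xi^2$-degrees of effective divisors take finitely many values in any bounded interval. The determinant of a subsheaf of $\mathcal W$ is a fixed divisor minus an effective one. Hence the slopes of the non-zero subsheaves of smaller rank are bounded above by a negative constant. Therefore $\mathcal W$ is stable for $\xi+\varepsilon\omega$ when $\varepsilon>0$ is small.

\textbf{Step 2.} Choose a smooth form $\alpha\in\xi$ and a function $\psi$ with $\alpha+dd^c\psi=\omega+[F]$. Choose smooth $\varphi_\varepsilon$ with $\alpha+\varepsilon\omega+dd^c\varphi_\varepsilon>0$. Using the regularized maximum, define K\"ahler metrics
$$\omega_\varepsilon=\alpha+\varepsilon\omega+dd^c\,\widetilde{\max}(\psi,\varphi_\varepsilon-C_\varepsilon).$$
For large constants $C_\varepsilon$, they equal $(1+\varepsilon)\omega$ on compact sets exhausting $U$.

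Let $h_\varepsilon$ be a Hermite--Einstein metric on $\mathcal W$ for $\omega_\varepsilon$ \cite{UY86}. By Step 1 and the Chern--Weil formula, its curvature tends to $0$ in $L^2$. By the small energy estimate for Yang--Mills connections \cite{Nak88}, it tends to $0$ locally uniformly on $U$. So $u_\varepsilon=\log|\theta|_{h_\varepsilon,\omega}$ satisfies $dd^cu_\varepsilon\ge-C\omega$ on any given compact subset of $U$, for small $\varepsilon$.

Embed a neighbourhood of each contracted point in a ball of $\mathbb C^N$ centred at that point. Let $K\subset U$ be the complement of slightly smaller open balls, and scale $h_\varepsilon$ so that $\max_Ku_\varepsilon=0$. For $x\in U\setminus K$, consider the complex hyperplane through $x$ orthogonal to $x$. It cuts out a positive-dimensional analytic set which lies in $\{|z|\ge|x|\}$ and has its boundary in $K$. On this set $u_\varepsilon+C_x|z|^2$ is plurisubharmonic. By the maximum principle, the $u_\varepsilon$ are locally uniformly bounded above on $U$.

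By Uhlenbeck compactness, a subsequence of $(\mathcal W,h_\varepsilon,\theta)$ converges on $U$, up to unitary gauge. The limit is a unitary flat bundle with a holomorphic map to $\Omega^1_U$, and this map is non-zero by the normalization.

\textbf{Step 3.} If the monodromy of the limit is infinite, we are done. Otherwise a finite \'etale cover $U'\to U$ carries a non-zero holomorphic $1$-form. Now $U'$ is the complement of finitely many points in a compact normal threefold which has a projective resolution. By \cite{SS85}, holomorphic $1$-forms on the smooth part of an isolated singularity of dimension at least three extend to a resolution. So $b_1(U')>0$, and we take an induced representation.
\end{proof}

We finish this section with the structure theorems that we quote.

\begin{theorem}\label{thm-quoted}
\ 
\begin{enumerate}
\item \textup{(\cite{OAI26}, with \cite{Has18}.)} A projective klt pair $(X,D)$ with $D$ rational and $K_X+D$ pseudo-effective has a good minimal model.
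\item \textup{(\cite{Ou25,HX26} and K\"ahler abundance, as recorded in the introduction of \cite{App26}. For numerical dimension zero, see \cite[Theorem 6.3]{MZ26}.)} A non-uniruled compact K\"ahler manifold has pseudo-effective canonical class and a good minimal model.
\item \textup{(\cite[Theorem A]{BGL22}.)} A compact K\"ahler klt space with numerically trivial canonical class has a quasi-\'etale cover which is a product of a torus, irreducible Calabi--Yau varieties and irreducible symplectic varieties.
\item \textup{(\cite{CDY22}, \cite[Lemma 20]{AgC23}.)} Let $U$ be a quasi-projective manifold which is special in the sense of Campana. Then every linear representation of $\pi_1(U)$ has virtually nilpotent image, and the quasi-Albanese map of $U$ is dominant with connected general fibre.
\end{enumerate}
\end{theorem}

In (3), the Calabi--Yau factors are projective, and the non-torus factors have no non-zero reflexive $1$-form on any quasi-\'etale cover. By \cite{Cam11}, $U$ is special if its logarithmic Kodaira dimension is zero. In general, $U$ has a canonical \textit{core fibration}. Its base is a point only if $U$ is special, and it is birational only if $U$ is of log general type.

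\section{The complement of the periodic divisors}
This section proves the following proposition, on which Theorem \ref{thm-main} rests. It does not use Theorem \ref{thm-quoted}.

\begin{proposition}\label{prop-key}
Let $X$ be a projective manifold satisfying Hypothesis, not covered by $\xi$-trivial curves. Suppose that $X$ has finitely many $G$-periodic prime divisors, with sum $\Delta$. Suppose also that $\vol(H+sK_X+t\Delta)$ is bounded for $s,t\ge0$, where $H$ is very ample. Then $\pi_1(X\setminus\Delta)$ has a linear representation with infinite image.
\end{proposition}

Consider the models $X_\varepsilon$ of Lemma \ref{lem-mmp}. The contracted divisors are the components of the negative part $N_\sigma(K_X+\varepsilon H+t\xi_1)$ for $t\gg0$. This set grows as $\varepsilon$ decreases, and its size is bounded by the Picard number. So it is constant for small $\varepsilon$. It is then independent of $H$, hence $G$-invariant and contained in $\Delta$.

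Fix $X'=X_{\varepsilon_0}$ with $\varepsilon_0$ small. It is isomorphic in codimension one to every $X_\varepsilon$ with $\varepsilon\le\varepsilon_0$. Let $K'$ and $H'$ be the images of $K_X$ and $H$, and let $A$ be any very ample divisor on $X'$. Since $K'+\varepsilon H'+t\xi_i$ lies in the closed movable cone for $t\gg0$, and $\xi_i^2=0$, we have
\begin{equation}\label{eq-pos}\tag{\ddag}
K'\xi_i\xi_jA^{n-3}\ge0,\qquad K'\xi_iA^{n-2}\ge0,\qquad K'^2\xi_iA^{n-3}\ge0.
\end{equation}

\begin{claim}\label{cl-c1}
Every $\xi$-trivial prime divisor of $X$ lies in $\Delta$, and $K'\xi A^{n-3}\equiv0$.
\end{claim}
\begin{proof}
\textbf{Step 1.} Put $\eta=\xi_1+\xi_2$. Let $S$ be the intersection of $n-2$ very general members of $|H|$. The class $\eta|_S$ is nef and big, so it has finitely many null curves. They are $\xi$-trivial by Lemma \ref{lem-curves}.

The $\xi$-trivial curves of $X$ form countably many families, none of which covers $X$. A family with a member in $S$ must sweep out a prime divisor $E$. That member is $E\cap S$, and so $E$ is $\xi$-trivial. Thus the null curves of $\eta|_S$ are the traces of the $\xi$-trivial prime divisors. These divisors are therefore finite in number, and we may assume that each is $G$-invariant. Some effective combination $F$ of them makes $(\eta-F)|_S$ ample.

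\textbf{Step 2.} If $L$ is a divisor with $-L|_S$ ample, then $H^1(X,L)=0$ (cf.~\cite{Kur13}). Indeed, $H^1(L-mH)=0$ on $S$ for all $m\ge0$ by Kodaira vanishing. This passes up from each hyperplane section by descending induction on $m$. The same conclusion holds if $-g^*L|_S$ is ample for some $g\in G$.

Let $j$ be a large integer. By Lemma \ref{lem-eigen}(1), there is $g\in G$ of length $O(\log j)$ such that $\lambda_1(g)$ and $\lambda_2(g)$ equal $\log j+O(1)$, and all other $\lambda_i(g)$ are negative. Since $G$ is abelian, $\|g^*\|\le j(\log j)^c$ for a constant $c$. Also, $g^*\eta-c_0j\eta$ is nef for a constant $c_0>0$. Put
$$a=(\log j)^{c+1},\qquad N=c_0aj,\qquad D=jK_X+H+NF.$$
Then $g^*(a\eta-D)$ is the sum of a nef class and $N(\eta-F)-jK_X-g^*H$. So it is ample on $S$ when $j$ is large.

\textbf{Step 3.} Let $\widetilde X$ be a common resolution of $X$, $X'$ and $X_{1/j}$. We omit pull-backs from the notation. Let $P$ be the pull-back of the image of $jK_X+H$ on $X_{1/j}$. Then $D-P$ is effective, and $P+t\xi_1$ and $P+t\xi_2$ are nef for $t\gg0$. We show that
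\begin{equation}\label{eq-vol}\tag{$*$}
\vol(D+2a\eta)\ge(P+2a\eta)^n-(P-a\eta)^n.
\end{equation}

Perturb the coefficients of $NF$ to rational numbers. Choose $\mathbb Q$-divisors $B$ and $R$ on $X$ whose classes are close to $2a\eta$ and $3a\eta$, with $R$ ample. For large and divisible $m$, let $\Sigma\subset\widetilde X$ be the pull-back of a general member of $|mR|$. By Step 2, $H^1(m(D+B-R))=0$. Hence
$$h^0(X,m(D+B))\ge h^0(\Sigma,m(D+B))\ge h^0(\Sigma,m(P+B)).$$
The last term is at least
$$\chi(m(P+B))-\chi(m(P+B-R))-\sum_{i\ge2}h^i(m(P+B))-\sum_{i\ge3}h^i(m(P+B-R)).$$

The asymptotic cohomological functions $\widehat h^i$ are continuous \cite{Kur06}. For nef classes they satisfy $\widehat h^i(P_1-P_2)\le\binom niP_1^{n-i}P_2^i$ \cite[Section 12]{Dem96}. Now $P+2a\eta$ is a nef class minus $t\xi_1$, and $P-a\eta$ is a nef class minus $t\eta$. Since $\xi_1^2=0$ and $\eta^3=0$, both sums are negligible when we let $m\to\infty$ and then remove the perturbations. This proves \eqref{eq-vol}.

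\textbf{Step 4.} For $i=1,2$ we have $P^{n-1}\xi_i=(P+t\xi_i)^{n-1}\xi_i\ge0$. So the right side of \eqref{eq-vol} is at least $3n(n-1)a^2P^{n-2}\xi_1\xi_2$. The left side is $O(a^n)$, by homogeneity and our assumption on volumes. Thus $P^{n-2}\xi_1\xi_2=O(a^{n-2})=o(j)$.

The class $jK_X+\frac12H+t\xi_1$ is big for $t\gg0$. Pushing it to $X_{1/j}$ and using the negativity lemma, we see that $P+t\xi_1-\frac12H$ is pseudo-effective. Hence so is $P+t\xi_1-bA$, with $b>0$ independent of $j$. As $P+t\xi_1$ is nef,
$$P^{n-2}\xi_1\xi_2\ge b^{n-3}PA^{n-3}\xi_1\xi_2=b^{n-3}(jK'+H')A^{n-3}\xi_1\xi_2.$$
Letting $j\to\infty$ and using \eqref{eq-pos}, we get $K'\xi_1\xi_2A^{n-3}=0$. The same holds for every pair of indices, so $K'\xi^2A^{n-3}=0$. Since $k\ge3$, we have $\xi^3A^{n-3}>0$. Lemma \ref{lem-hodge} and \eqref{eq-pos} now give the claim.
\end{proof}

Let $\widehat X\to X'$ be a resolution which is an isomorphism over the smooth locus. As $X'$ is smooth in codimension two, $K_{\widehat X}\xi A^{n-3}\equiv0$.

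\begin{claim}\label{cl-c2}
The bundle $\Omega^1_{\widehat X}$ is $\xi^2A^{n-3}$-semistable, and $c_2(\widehat X)\xi A^{n-3}=0$.
\end{claim}
\begin{proof}
Let $\widehat H$ be ample on $\widehat X$. As in Lemma \ref{lem-mmp}, $K_{\widehat X}+\varepsilon\widehat H+t\xi_i$ is big for $t\gg0$. The generic semipositivity theorem for pairs \cite[Theorem 1.3]{CP19} then shows that $K_{\widehat X}+\varepsilon\widehat H+t\xi_i-c_1(\mathcal S)$ is pseudo-effective for every subsheaf $\mathcal S\subset\Omega^1_{\widehat X}$. Hence $c_1(\mathcal S)\xi_i\xi_jA^{n-3}\le0$. This proves semistability, and \eqref{eq-langer} gives $c_2\xi A^{n-3}\ge0$.

Fix $i$ and a large integer $m$. By Dirichlet's theorem, there are Cartier divisors $L_s$ on $X'$ with $L_s-(mA+s\xi_i)\to0$ along a sequence $s\to\infty$. Let $Z$ be a subvariety of dimension $d>0$ through a very general point. Then
$$L_s^d\cdot Z\ge A^d\cdot Z+s\,\xi_iA^{d-1}\cdot Z.$$
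The number $\xi_iA^{d-1}\cdot Z$ is positive, and takes finitely many values when $A^d\cdot Z$ is bounded. So $\min_ZL_s^d\cdot Z\to\infty$. By \cite[Theorem 3.1]{EKL95}, the Seshadri constant of $L_s$ at a very general point tends to infinity.

Kawamata--Viehweg vanishing gives $h^0(L_s)=\chi(\widehat X,L_s)$. Divide the inequality of Lemma \ref{lem-count} by $s$ and let $s\to\infty$. By Riemann--Roch and $\xi_i^2=0$, we obtain
$$\int_{\widehat X}\xi_i\,e^{mA}\operatorname{td}(\widehat X)\le\frac{\xi_i(mA)^{n-1}}{(n-1)!}\qquad(m\gg0).$$
The numbers in \eqref{eq-pos} vanish by Claim \ref{cl-c1}. Comparing the coefficients of $m^{n-3}$ therefore gives $c_2\xi_iA^{n-3}\le0$.
\end{proof}

Cut out $\widehat X=X_n\supset\dots\supset X_3=M$ by very general members of $|A|$. The class $\xi|_M$ is nef and big. Let $\widehat\Delta$ be the union of the transform of $\Delta$ and the exceptional locus of $\widehat X\to X'$.

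\begin{claim}\label{cl-null}
Every surface in $\Null(\xi|_M)$ is $\xi$-trivial and lies in $\widehat\Delta$.
\end{claim}
\begin{proof}
Exceptional surfaces of $M$ map to points of $X'$. So we only consider subvarieties not contained in the exceptional locus. Call such a subvariety $S$ \textit{null} if $\xi^2A^{\dim S-2}\cdot S=0$.

\textbf{Step 1.} Let $d\ge4$ and $\Theta=A^{d-4}$. We show that an irreducible family of null subvarieties of codimension two which covers $X_d$ has dimension two.

Suppose not. Take two distinct members $S,S'$ through a very general point $x$. A general one-parameter subfamily containing $S$ sweeps out a moving divisor $E$. The class $\xi$ is not big on the threefold sections of $E$, since these are covered by null surfaces. So $\xi^3\Theta E=0$. On the other hand $\xi^2\Theta E\ne0$, because $E$ moves and $\xi|_M$ is big.

Apply Lemma \ref{lem-hodge} twice. On a resolution of the total space of the subfamily, it shows that $\xi\Theta S$ is a multiple of $\xi^2\Theta E$. On $X_d$, it shows that $\xi^2\Theta E$ is a multiple of $\xi^3\Theta$. A general one-parameter subfamily containing $S'$ sweeps out a divisor $E'\not\supset S$, again with $\xi^3\Theta E'=0$. Hence $\xi\Theta\cdot S\cdot E'=0$. So $S\cap E'$ contains a $\xi$-trivial curve through $x$, a contradiction.

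\textbf{Step 2.} Containing a null subvariety imposes at least three conditions on $|A|$. By Step 1, $X_{d-1}$ contains no member of a covering family as above. So a null divisor of $X_{d-1}$ belongs to a family which sweeps out a divisor of $X_d$, and it is the trace of that divisor. By induction, a null surface of $M$ is the trace of a null divisor $E\subset\widehat X$.

The sheaf $\mathcal E=\ker(\Omega^1_{\widehat X}\to\Omega^1_E)$ has degree zero against $\xi^2A^{n-3}$, so it is semistable. The conormal sequence gives
$$\disc(\mathcal E)=\disc(\Omega^1_{\widehat X})+2K_{\widehat X}E+(n+1)E^2.$$
By \eqref{eq-langer} and the previous claims, $E^2\xi A^{n-3}\ge0$. Lemma \ref{lem-hodge} gives $E\xi A^{n-3}=0$. Since $A$ is big on $E$, this divisor is $\xi$-trivial. It lies in $\widehat\Delta$ by Claim \ref{cl-c1}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop-key}]
We have $\disc(\Omega^1_{\widehat X})\xi A^{n-3}=0$ for every ample $A$ on $X'$. If $n\ge4$, polarizing this identity gives $\disc(\Omega^1_{\widehat X})\xi^2A^{n-4}=0$. By Lemma \ref{lem-restrict}, applied $n-3$ times, $\Omega^1_{\widehat X}|_M$ is $\xi^2$-semistable. The one-dimensional components of $\Null(\xi|_M)$ are $\xi$-trivial by definition. So Proposition \ref{prop-flat} applies to $\Omega^1_{\widehat X}|_M\to\Omega^1_M$.

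By Claim \ref{cl-null}, $\pi_1(M\setminus\Null(\xi|_M))$ is a quotient of $\pi_1(M\setminus\widehat\Delta)$. The latter group equals $\pi_1(\widehat X\setminus\widehat\Delta)$ by the Lefschetz theorem for quasi-projective manifolds \cite{GM88}. Finally, $\widehat X\setminus\widehat\Delta$ and $X\setminus\Delta$ are smooth and isomorphic in codimension one, so they have the same fundamental group.
\end{proof}

\section{Splitting off the torus, Proof of Theorem \ref{thm-main}}
We first examine the Calabi--Yau factors in Theorem \ref{thm-quoted}(3).

\begin{proposition}\label{prop-cy}
Let $G$ act by pseudo-automorphisms on an irreducible Calabi--Yau variety $Y$. Suppose that the action is biregular, and satisfies Hypothesis, on some smooth projective model $X$ of $Y$. Then $Y$ contains a $G$-periodic prime divisor.
\end{proposition}
\begin{proof}
Suppose not. Among the equivariant fibrations $X\dashrightarrow Z$ whose base satisfies Hypothesis, choose one with $\dim Z$ minimal.

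If $Z$ were covered by $\xi$-trivial curves, the nef reduction of $\xi$ (see \cite{Leh14} for real classes) would be an equivariant fibration of $Z$ with positive-dimensional $\xi$-trivial fibres. By Lemma \ref{lem-curves}, the first relative dynamical degree of $g_1$ would be $1$. By the product formula and Lemma \ref{lem-fib}, the base would satisfy Hypothesis, against minimality. So $Z$ is not covered by such curves.

Take a resolution $q:W\to Y$ such that $\pi:W\to Z$ is a morphism. The pull-back of a periodic divisor of $Z$ is $q$-exceptional, since $Y$ has no periodic divisor. So $Z$ has finitely many periodic prime divisors. Let $\Delta$ be their sum.

The canonical divisor $K_W$ is effective and $q$-exceptional, and $K_W-\pi^*K_Z$ is pseudo-effective by \cite{BP08}. Take very ample divisors $H$, $A_W$, $A_Y$ on $Z$, $W$, $Y$, with $q^*A_Y-\pi^*H-A_W$ big. Using Fujita approximation for the first inequality, we get, for $s,t\ge0$,
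\begin{align*}
\vol(H+sK_Z+t\Delta)&\le\vol(A_W+\pi^*(H+sK_Z+t\Delta))\\
&\le\vol(q^*A_Y+sK_W+t\pi^*\Delta)=\vol(A_Y).
\end{align*}
So Proposition \ref{prop-key} applies to $Z$.

There is a smooth open set $U\subset Y$, with complement of codimension at least two, which maps dominantly to $Z\setminus\Delta$. The image of $\pi_1(U)$ has finite index in $\pi_1(Z\setminus\Delta)$. Hence $\pi_1(U)$ has an infinite linear quotient. The logarithmic Kodaira dimension of $U$ is zero, so this quotient is virtually nilpotent by Theorem \ref{thm-quoted}(4). Thus a finite \'etale cover of $U$ has $b_1>0$, and so it carries a non-zero logarithmic $1$-form. This is a reflexive $1$-form on a quasi-\'etale cover of $Y$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-main}]
We may assume that $X$ is smooth. In case (b) we replace $D$ by the positive part of its crepant pull-back to an equivariant log resolution.

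By \cite[Theorem 4.1]{AC08}, the closures of the very general orbits of one automorphism are the fibres of a meromorphic map. Apply this successively to generators of $G$. We get a fibration with trivial action on the base, whose very general fibre is $V$. By the product formula, $V$ satisfies Hypothesis with the same $k$. It also inherits (a), (b) or (c). So we may assume that $X=V$ has a Zariski dense orbit.

\medskip\noindent
\textbf{Step 1.} Suppose that we have a bimeromorphic contraction $X\dashrightarrow X_0$, where $X_0$ is K\"ahler and klt with $K_{X_0}\sim_{\mathbb Q}0$, and that the set of contracted divisors is invariant. Let $T_0\times\prod Y_i\to X_0$ be the cover of Theorem \ref{thm-quoted}(3). The group $G$ lifts to it by pseudo-automorphisms.

There is no non-zero map between the summands of the tangent sheaf given by different factors. So we may assume that $G$ preserves each summand, and acts diagonally. Each factor is the base of an equivariant fibration of a finite cover of $X$, and hence has a model with biregular action. By Lemma \ref{lem-fib} and the uniqueness of $\xi_1$, exactly one factor satisfies Hypothesis, and the others have null entropy. Call it the \textit{active} factor.

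\textit{The active factor is not symplectic.} Otherwise, let $2m$ be its dimension, and let $\sigma$ span $H^{2,0}$ of its smooth model. The class $(\sigma\bar\sigma)^{m-1}$ is invariant. Suppose that $\xi_i(\sigma\bar\sigma)^{m-1}=0$. Then a positive current in $\xi_i$ is supported on the invariant divisor where $\sigma$ degenerates, which is impossible as $\lambda_i\ne0$. So this product is a non-zero eigenvector in the dual of $H^{1,1}$. It follows that $d_1(g^{-1})\ge e^{\lambda_i(g)}$ for all $i$ and $g$, and hence $d_1(g^{-1})=d_1(g)$. But a simplex of dimension $r\ge2$ is not centrally symmetric.

\textit{If the active factor is $T_0$, then \textup{(1)} holds.} On the Lie algebra of $T_0$, the element $g_1$ has one eigenvalue of modulus $\rho>1$, and $k-1\ge2$ eigenvalues of modulus less than $1$. The product of all the moduli is $1$, so none of them equals $\rho^{-1}$. Consider an irreducible factor of the characteristic polynomial on $H_1(T_0,\mathbb Z)$ with a root on the unit circle. It is reciprocal, so it has no root of modulus $\rho$. By Kronecker's theorem it is cyclotomic. Therefore $T_0$ is equivariantly isogenous to $T\times T_1$, where $\dim T=k$ and $g_1$ has null entropy on $T_1$. By Lemma \ref{lem-fib}, so has $G$. We take for $Y$ a model of $T_1\times\prod Y_i$.

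\medskip\noindent
\textbf{Step 2.} We prove (1) in case (b), which includes (a) for projective $X$. Let $\Delta\supset\operatorname{Supp}D$ be a reduced periodic divisor. For small rational $\varepsilon>0$, the pair $(X,D+\varepsilon\Delta)$ has a good minimal model $X_0$ by Theorem \ref{thm-quoted}(1). By \cite{FG14}, $G$ acts through a finite group on its spaces of log pluricanonical forms. Since there is a dense orbit, the log canonical divisor of $X_0$ is torsion.

As $K_X+D$ is pseudo-effective, $\Delta$ is contracted. So the number of its components is bounded by the Picard number, and we may take $\Delta$ to be the sum of all periodic prime divisors. The contracted divisors are the components of $N_\sigma(K_X+D+\varepsilon\Delta)$, which is invariant. Thus Step 1 applies. Neither $X_0$ nor any $Y_i$ contains a periodic divisor. By Proposition \ref{prop-cy}, the active factor is the torus.

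\medskip\noindent
\textbf{Step 3.} We prove (1) in case (a). By \cite[Theorem A]{NZ09}, automorphisms act with finite order on the base of the Iitaka fibration. So $\kappa(X)\le0$. Theorem \ref{thm-quoted}(2) gives a model $X_0$ as in Step 1, whose contracted divisors are the components of the pluricanonical divisor. If the active factor is not the torus, it is Calabi--Yau, hence projective. We then apply Step 2 to its smooth model.

\medskip\noindent
\textbf{Step 4.} We prove (1) in case (c). Here $\xi$ is big. By Lemma \ref{lem-fib}, neither $X$ nor its equivariant finite covers have an equivariant fibration with base of dimension strictly between $0$ and $n$. Every invariant class is orthogonal to $\xi^{n-1}$, since no sum of $n-1$ distinct $\lambda_i$ vanishes.

If $X$ is not projective, then it is not rationally connected. As the MRC fibration is equivariant, $X$ is not uniruled, and Step 3 applies. Here the cover has only one factor. Also, $K_X\xi^{n-1}=0$ and Lemma \ref{lem-hodge} show that $K_X$ has numerical dimension zero.

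Suppose that $X$ is projective. The periodic prime divisors lie in $\Null(\xi)$, so their sum $\Delta$ is finite. We may assume that it has simple normal crossings. For a big class $L$ we have $\vol(L)\le(L\xi^{n-1})^n/(\xi^n)^{n-1}$. So Proposition \ref{prop-key} applies, and $K_X+\Delta$ is not big. The core fibration of $U=X\setminus\Delta$ is equivariant, so $U$ is special. The same holds for its finite \'etale covers.

By Theorem \ref{thm-quoted}(4), one such cover $U'$ has a non-constant quasi-Albanese map. This map is an equivariant fibration, and hence it is birational. The level sets of a non-constant regular function on $U'$ would be infinitely many divisors orthogonal to $\xi^{n-1}$. So there is no such function, and the quasi-Albanese variety is not an algebraic torus. Its maximal abelian quotient is thus non-zero, and so has dimension $n$. This gives (1), with $Y$ a point.

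\medskip\noindent
\textbf{Step 5.} We deduce (2) and (3) from (1). On $T$, the linear parts of $G$ are diagonal in suitable coordinates $z_1,\dots,z_k$, and $\xi_i=\sqrt{-1}\,dz_i\wedge d\bar z_i$. No non-zero lattice vector has $z_i=0$, because $g_i$ would contract it to $0$.

Let $\widetilde X\to X$ be the Galois closure of the finite cover defined by $T\times Y\dashrightarrow X$, with group $\Gamma$. The branch divisor of $\widetilde X\dashrightarrow T\times Y$ is invariant. It does not dominate $Y$, since $T$ has no non-zero invariant $(1,1)$-class. So the Stein factorization $\pi:\widetilde X\dashrightarrow\widetilde Y$ of the map to $Y$ has general fibre bimeromorphic to an \'etale cover $T'$ of $T$.

For $\phi\in\Gamma$, the group $G$ has null entropy on the image of $(\pi,\pi\circ\phi)$. By Lemma \ref{lem-fib}, the general fibres of this map have dimension at least $k$. Hence $\phi$ permutes the general fibres of $\pi$. We obtain an equivariant fibration $X\dashrightarrow B=\widetilde Y/\Gamma$. Its general fibre is bimeromorphic to $T'/\Phi$, where $\Phi\subset\Gamma$ is the kernel of the action on $\widetilde Y$.

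Each $\phi\in\Phi$ fixes the classes $\xi_i$, so its linear part is diagonal. If $\phi$ is not a translation, a positive-dimensional fixed locus would give a non-zero subtorus inside a coordinate hyperplane. We have just excluded this. So $\Phi$ acts freely outside a finite set, and (2) holds.

If $k=n$, then $B$ is a point, and $G$ acts biregularly on $T'$ and on $T'/\Phi$. A periodic subvariety of $T'$ of dimension $d$ with $0<d<n$ would be orthogonal to $\xi^d$, since no proper non-empty subfamily of the $\lambda_i$ has sum zero. This is impossible, as $\xi$ is K\"ahler on $T'$. Finally, the total transform of the indeterminacy locus of $X\dashrightarrow T'/\Phi$ is an invariant proper analytic subset, hence finite. By Zariski's main theorem the map is holomorphic, also on the original normal space $X$. This proves (3).
\end{proof}

\begin{thebibliography}{BCHM10}
\bibitem[AgC23]{AgC23} R. Aguilar Aguilar and F. Campana, The nilpotent quotients of normal quasi-projective varieties with proper quasi-Albanese map, arXiv:2301.11232.
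\bibitem[AC08]{AC08} E. Amerik and F. Campana, Fibrations m\'eromorphes sur certaines vari\'et\'es \`a fibr\'e canonique trivial, Pure Appl. Math. Q. 4 (2008).
\bibitem[App26]{App26} Algebraic approximation of minimal K\"ahler varieties, preprint, arXiv:2612.29544.
\bibitem[BGL22]{BGL22} B. Bakker, H. Guenancia and C. Lehn, Algebraic approximation and the decomposition theorem for K\"ahler Calabi--Yau varieties, Invent. Math. 228 (2022).
\bibitem[BV89]{BV89} D. Barlet and J. Varouchas, Fonctions holomorphes sur l'espace des cycles, Bull. Soc. Math. France 117 (1989).
\bibitem[BP08]{BP08} B. Berndtsson and M. P\u aun, Bergman kernels and the pseudoeffectivity of relative canonical bundles, Duke Math. J. 145 (2008).
\bibitem[BCHM10]{BCHM10} C. Birkar, P. Cascini, C. Hacon and J. McKernan, Existence of minimal models for varieties of log general type, J. Amer. Math. Soc. 23 (2010).
\bibitem[BDPP13]{BDPP13} S. Boucksom, J.-P. Demailly, M. P\u aun and T. Peternell, The pseudo-effective cone of a compact K\"ahler manifold and varieties of negative Kodaira dimension, J. Algebraic Geom. 22 (2013).
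\bibitem[CDY22]{CDY22} B. Cadorel, Y. Deng and K. Yamanoi, Hyperbolicity and fundamental groups of complex quasi-projective varieties, arXiv:2212.12225; see also Part III, Theorem A, arXiv:2512.20360.
\bibitem[Cam11]{Cam11} F. Campana, Orbifoldes g\'eom\'etriques sp\'eciales et classification bim\'eromorphe des vari\'et\'es k\"ahl\'eriennes compactes, J. Inst. Math. Jussieu 10 (2011).
\bibitem[CP19]{CP19} F. Campana and M. P\u aun, Foliations with positive slopes and birational stability of orbifold cotangent bundles, Publ. Math. IH\'ES 129 (2019).
\bibitem[CT15]{CT15} T. Collins and V. Tosatti, K\"ahler currents and null loci, Invent. Math. 202 (2015).
\bibitem[Dem92]{Dem92} J.-P. Demailly, Regularization of closed positive currents and intersection theory, J. Algebraic Geom. 1 (1992).
\bibitem[Dem96]{Dem96} J.-P. Demailly, $L^2$ vanishing theorems for positive line bundles and adjunction theory, Lecture Notes in Math. 1646 (1996).
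\bibitem[Din12]{Din12} T.-C. Dinh, Tits alternative for automorphism groups of compact K\"ahler manifolds, Acta Math. Vietnam. 37 (2012).
\bibitem[DNT12]{DNT12} T.-C. Dinh, V.-A. Nguy\^en and T. T. Truong, On the dynamical degrees of meromorphic maps preserving a fibration, Commun. Contemp. Math. 14 (2012).
\bibitem[DS04]{DS04} T.-C. Dinh and N. Sibony, Groupes commutatifs d'automorphismes d'une vari\'et\'e k\"ahl\'erienne compacte, Duke Math. J. 123 (2004).
\bibitem[EKL95]{EKL95} L. Ein, O. K\"uchle and R. Lazarsfeld, Local positivity of ample line bundles, J. Differential Geom. 42 (1995).
\bibitem[FG14]{FG14} O. Fujino and Y. Gongyo, Log pluricanonical representations and the abundance conjecture, Compos. Math. 150 (2014).
\bibitem[GM88]{GM88} M. Goresky and R. MacPherson, Stratified Morse theory, Springer, 1988.
\bibitem[HX26]{HX26} C. Hacon and L. Xie, On the K\"ahler MMP and the transcendental base-point-free theorem, arXiv:2607.24986.
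\bibitem[Has18]{Has18} K. Hashizume, On the non-vanishing conjecture and existence of log minimal models, Publ. RIMS 54 (2018).
\bibitem[HL19]{HL19} F. Hu and S. Li, Free abelian group actions on normal projective varieties: sub-maximal dynamical rank case, arXiv:1907.00229.
\bibitem[HTZ16]{HTZ16} F. Hu, S.-L. Tan and D.-Q. Zhang, Periodic subvarieties of a projective variety under the action of a maximal rank abelian group of positive entropy, arXiv:1604.02684.
\bibitem[Kur06]{Kur06} A. K\"uronya, Asymptotic cohomological functions on projective varieties, Amer. J. Math. 128 (2006).
\bibitem[Kur13]{Kur13} A. K\"uronya, Positivity on subvarieties and vanishing of higher cohomology, Ann. Inst. Fourier 63 (2013).
\bibitem[Lan04]{Lan04} A. Langer, Semistable sheaves in positive characteristic, Ann. of Math. 159 (2004).
\bibitem[Leh14]{Leh14} B. Lehmann, Numerical triviality and pseudo-effective divisors, J. Reine Angew. Math. 695 (2014).
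\bibitem[Li26]{Li26} S. Li, Free abelian group actions on projective fibered varieties, arXiv:2610.25778.
\bibitem[MZ26]{MZ26} S. Matsumura and G. Zhong, Positivity of compact K\"ahler varieties admitting an int-amplified endomorphism, arXiv:2609.09869.
\bibitem[MM86]{MM86} Y. Miyaoka and S. Mori, A numerical criterion for uniruledness, Ann. of Math. 124 (1986).
\bibitem[Nak88]{Nak88} H. Nakajima, Compactness of the moduli space of Yang--Mills connections in higher dimensions, J. Math. Soc. Japan 40 (1988).
\bibitem[NZ09]{NZ09} N. Nakayama and D.-Q. Zhang, Building blocks of \'etale endomorphisms of complex projective manifolds, Proc. Lond. Math. Soc. 99 (2009).
\bibitem[OAI26]{OAI26} OpenAI, Log abundance in characteristic zero, preprint, 24 September 2026, github.com/openai/math.
\bibitem[Ou25]{Ou25} W. Ou, A characterization of uniruled compact K\"ahler manifolds, arXiv:2501.18088.
\bibitem[SS85]{SS85} D. van Straten and J. Steenbrink, Extendability of holomorphic differential forms near isolated hypersurface singularities, Abh. Math. Sem. Univ. Hamburg 55 (1985).
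\bibitem[UY86]{UY86} K. Uhlenbeck and S.-T. Yau, On the existence of Hermitian--Yang--Mills connections in stable vector bundles, Comm. Pure Appl. Math. 39 (1986).
\bibitem[Zha16]{Zha16} D.-Q. Zhang, $n$-dimensional projective varieties with the action of an abelian group of rank $n-1$, Trans. Amer. Math. Soc. 368 (2016).
\bibitem[Zho20]{Zho20} G. Zhong, Compact K\"ahler threefolds with the action of an abelian group of maximal rank, arXiv:2003.03760.
\bibitem[Zho22]{Zho22} G. Zhong, Existence of the equivariant minimal model program for compact K\"ahler threefolds with the action of an abelian group of maximal rank, arXiv:2203.07243.
\end{thebibliography}

\end{document}
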